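\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\dist}{\mathsf d}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Reg}{\mathcal R}
\numberwithin{equation}{section}

\begin{document}
\title{Stability of Optimal Transport Maps\\ under a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that quadratic optimal transport maps on an $\RCD(K,N)$ space are H\"older continuous functions of the target measure. The source needs only a bounded density and a bounded support, and the targets are arbitrary measures on a fixed ball. Kitagawa, Letrouit and M\'erigot conjectured that quantitative stability extends to spaces with synthetic curvature bounds. Under a Ricci bound this was known for Kantorovich potentials, while estimates for maps required a sectional bound. Our exponent is of order $1/N$. We show that no exponent larger than $2/(1+\sqrt{N-1})$ is possible for integers $N\geq5$, so that the dimension-free exponents of the Euclidean theory do not persist. Under a sectional lower bound, the same approach gives the optimal exponent $1/4$. The proof combines an error bound in terms of the duality gap with a version of Mather's shortening lemma for Ricci bounds, which we obtain by following the Jensen--Shannon divergence of two moving heat kernels.
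\end{abstract}

\section{Introduction}

Let $(X,\dist,\m)$ be a metric measure space and let $\mu,\nu$ be probability measures on $X$. The quadratic Monge problem reads
\begin{equation}\label{eq:monge}
\inf_{T_\sharp\mu=\nu}\int_X\frac12\dist(x,T(x))^2\,d\mu(x).
\end{equation}
We work on $\RCD(K,N)$ spaces, the synthetic counterpart of Riemannian manifolds with $\Ric\geq K$ and dimension at most $N$. This class contains such manifolds, their measured Gromov--Hausdorff limits, and finite dimensional Alexandrov spaces. If $\mu\ll\m$, Problem \eqref{eq:monge} has a unique solution $T_\nu$ \cite{GRS}. We ask whether it satisfies an estimate
\begin{equation}\label{eq:question}
\|\dist(T_\nu,T_{\nu'})\|_{L^2(\mu)}\leq C\,W_1(\nu,\nu')^{\alpha}.
\end{equation}

Kitagawa, Letrouit and M\'erigot proved such estimates, for maps and for Kantorovich potentials, on smooth manifolds. They conjectured that these results extend to spaces with synthetic curvature bounds; see \cite[Section 1.2]{KLM} and the formulation in \cite{HZ}. Han and Zhu \cite{HZ} confirmed this for potentials on $\RCD(K,N)$ spaces, and for maps on Alexandrov spaces. To our knowledge, the case of maps under a Ricci bound has remained open, even for smooth manifolds if the constant may depend on the curvature only through $K$.

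The obstacle is geometric. The gradient of a potential gives the initial velocity of a transport geodesic, whereas the map gives its endpoint. A sectional bound relates the two through Toponogov's theorem, which is not available under a Ricci bound.

\subsection{Overview of the main contributions}

\paragraph*{H\"older stability of maps} We prove \eqref{eq:question} on every $\RCD(K,N)$ space, with $\alpha=1/(720N+2)$ (Theorem \ref{th:stability}). We assume only that the measures are supported in a ball and that the density of $\mu$ is bounded above. The constant depends on $K$, $N$, the radius and the density bound. The estimate extends to optimal couplings when both marginals vary.

\paragraph*{The exponent depends on the dimension} We construct closed $N$-dimensional manifolds, with uniform bounds on Ricci curvature and diameter, which force $\alpha\leq2/(1+\sqrt{N-1})$ (Theorem \ref{th:example}). In contrast, a sectional lower bound gives $\alpha=1/4$ in every dimension, which is already optimal in $\R^2$.

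\paragraph*{A dual error bound} Our starting point is an idea of Cazelles, Pauwels and Portales \cite{CPP}. In $\R^d$, they bound the error on the map directly by the integrated Fenchel--Young gap, without estimating potentials. A proximal step gives pointwise control away from the singularities of the potential, the singular set is shown to be small, and the step size is optimized. We follow this scheme in Section \ref{sec:errorBound}. The regular set is now the range of a proximal map of step about $\eta$, and its complement has measure $O(\eta)$. At a regular point, the transport geodesic extends backward, and the gap bounds the excess action of any curve that branches off from it.

\paragraph*{A shortening inequality} It remains to show that two almost minimizing curves which are close at one interior time stay close. This is Theorem \ref{th:shortening}, the main new ingredient. We place a heat kernel at each of the two moving points. Laplacian comparison forces both kernels to follow almost the same velocity field. A common velocity field does not change their Jensen--Shannon divergence, so the kernels cannot separate quickly.

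\subsection{Related work}

\paragraph*{Stability in Euclidean space} Estimates of the form \eqref{eq:question} were studied in \cite{Gigli11,DM}, among others. The error bound of \cite{CPP} combines Carlier's remainder for the Fenchel--Young inequality \cite{Carlier} with the singular set estimate of \cite{CDM}. Independently, M\'erigot \cite{Merigot} obtained the exponent $1/4$ for bounded densities, which is optimal \cite{Letrouit}. Later work treats unbounded supports \cite{Ruan}, the exponent $1/3$ with respect to $W_2$ \cite{OpenAI,WW}, and sharp estimates for potentials \cite{LM,HZ2}. For curved spaces, the closest works are \cite{KLM,HZ}; see Section \ref{sec:comparison}.

\paragraph*{Geodesics under Ricci bounds} Mather's shortening lemma is classical on a fixed smooth manifold \cite[Chapter 8]{Villani}. Under a Ricci bound, Colding and Naber \cite{CN} controlled the geometry of small balls along the interior of a geodesic. Deng \cite{Deng} extended their work to $\RCD(K,N)$ spaces and deduced that geodesics do not branch. Theorem \ref{th:shortening} is a quantitative form of non-branching, which also allows distinct endpoints and non-minimizing curves. Its proof does not use \cite{CN,Deng}, but it borrows from \cite{CN} the idea of applying the heat flow to distance functions from both endpoints. Detecting branching through the entropy of a mixture goes back to Rajala and Sturm \cite{RS}. The way we use the gradient estimate comes from Kuwada's duality \cite{Kuwada}.

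\paragraph*{Contact sets and examples} Measuring the range of a proximal map by a transport argument is the Alexandrov--Bakelman--Pucci method; see \cite{WZ} for Ricci bounds. Our examples are compact variants of the warped products with which Pan and Wei \cite{PW} produced Ricci limit spaces of non-integer Hausdorff dimension.

\subsection{Notation}
We write $\dist_z=\dist(z,\cdot)$. For a function $f$, $\Lip f$ is its Lipschitz constant and $\lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/\dist(x,y)$. Geodesics are minimizing and have constant speed. The metric speed of a Lipschitz curve $\gamma$ is $|\dot\gamma|$. The set of probability measures on $B$ is $\mathcal P(B)$, and $W_p$ is the Wasserstein distance. On $X\times X$ we use the $\ell^2$ product metric. For $t\in(0,1)$ we set $\bar t=\min\{t,1-t\}$.

\section{Preliminaries on optimal transport and Ricci bounds}

\begin{assumption}\label{ass}
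The space $(X,\dist,\m)$ is $\RCD(K,N)$, with $1<N<\infty$ and $\m$ of full support. The set $B$ is a closed ball of radius $R$, and $\mu\in\mathcal P(B)$ satisfies $\mu\leq M\m/\m(B)$.
\end{assumption}

After rescaling $\dist$ and $\m$ and decreasing $K$, we may assume
\[
R=\tfrac12,\qquad \m(B)=1,\qquad K=-\kappa<0.
\]
We do so in all proofs except that of Theorem \ref{th:example}. Then $B$ has diameter at most $1$. The letters $C,c$ denote positive constants depending only on $\kappa$, $N$ and, where $\mu$ is involved, $M$. We also set $\tau_0=1/(1+5\kappa)$.

\subsection{Primal and dual problems}

The space $X$ is geodesic and its closed balls are compact. For a continuous $\psi\colon B\to\R$, define
\begin{equation}\label{eq:gap}
\varphi(x)=\min_{y\in B}\Big\{\frac12\dist(x,y)^2-\psi(y)\Big\},\qquad
G(x,y)=\frac12\dist(x,y)^2-\varphi(x)-\psi(y)\geq0.
\end{equation}
The function $G$ is the analogue of the Fenchel--Young gap. By Kantorovich duality \cite[Theorem 5.10]{Villani}, for any two measures in $\mathcal P(B)$ there is a pair $(\varphi,\psi)$ as in \eqref{eq:gap} such that a coupling is optimal if and only if it is concentrated on $\{G=0\}$. Such a pair maximizes the dual problem, and both functions may be chosen $1$-Lipschitz on $B$.

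We use the following result. It is \cite[Theorem 1.1]{CM}, which applies to $\RCD$ spaces by \cite{RS}.

\begin{proposition}\label{prop:density}
Let $\mu_0,\mu_1\in\mathcal P(B)$ with $\mu_0\leq M\m$. The optimal coupling is unique and induced by a map. It is the law of $(\gamma_0,\gamma_1)$ for a random geodesic $\gamma$ such that, for $0\leq t<1$, the law of $\gamma_t$ is at most $M(1-t)^{-N}e^{t\sqrt{\kappa N}}\m$.
\end{proposition}

\subsection{The heat flow}

On an $\RCD$ space, the pairing $\langle\nabla f,\nabla h\rangle$ is symmetric and bilinear, and obeys the chain and Leibniz rules. Locally Lipschitz functions satisfy $|\nabla f|\leq\lip f$ almost everywhere \cite{AGS,Gigli15}. Let $P_\tau f(x)=\int f\,p_\tau(x,\cdot)\,d\m$ be the heat semigroup. We need three standard facts.

\begin{proposition}\label{prop:heat}
The following hold.
\begin{enumerate}
\item[(a)] (Heat kernel, \cite{AGS,AGMR,JLZ}.) Each $p_\tau(x,\cdot)$ is a probability density and belongs to $W^{1,2}$. For fixed $\tau$ and bounded $A\subset X$, the kernel $p_\tau$ is bounded and Lipschitz on $A\times X$. The curve $\tau\mapsto p_\tau(x,\cdot)$ is $C^1$ in $L^2(\m)$, and
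\[
\int f\,\partial_\tau p_\tau(x,\cdot)\,d\m=-\int\langle\nabla f,\nabla p_\tau(x,\cdot)\rangle\,d\m\qquad(f\in W^{1,2}).
\]
For bounded Lipschitz $f$, we have $P_\tau f\to f$ pointwise as $\tau\to0$.
\item[(b)] (Gradient estimates, \cite[Section 6]{AGS}, \cite{AGMR}.) If $f\in W^{1,2}$ is bounded and Lipschitz, then $(\lip P_\tau f)^2\leq e^{2\kappa\tau}P_\tau(|\nabla f|^2)$ at every point of $X$. If $f$ is bounded, then $\Lip P_\tau f\leq e^{\kappa\tau}\|f\|_\infty/\sqrt{2\tau}$.
\item[(c)] (Laplacian comparison, \cite[Section 5]{Gigli15}.) If $z\in X$ and $h\geq0$ is Lipschitz with bounded support, then
\[
-\int\langle\nabla\dist_z^2,\nabla h\rangle\,d\m\leq2\int\big(N+\sqrt{\kappa N}\,\dist_z\big)h\,d\m.
\]
\end{enumerate}
\end{proposition}

The bound in (c) is the usual one, simplified with $u\coth u\leq1+u$. We use it through the following consequence, proved in Appendix \ref{app:moment}.

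\begin{lemma}\label{lem:moment}
For $x,z\in X$ and $0<\tau\leq\tau_0$,
\[
P_\tau(\dist_z^2)(x)\leq\dist(x,z)^2+\tau\big(4N+2\sqrt{\kappa N}\,\dist(x,z)\big).
\]
\end{lemma}

\section{Main results on the stability of maps and couplings}

\subsection{An error bound and H\"older stability}

Throughout, $\alpha$ denotes the exponent
\begin{equation}\label{eq:alpha}
\alpha=\begin{cases}
\dfrac1{720N+2}&\text{in general},\\[2ex]
\dfrac14&\text{if, in addition, $(X,\dist)$ has curvature at least $K$ in the sense of Alexandrov.}
\end{cases}
\end{equation}
The stability estimate rests on the following error bound, proved in Section \ref{sec:errorBound}.

\begin{theorem}\label{th:error}
Under Assumption \ref{ass}, there is $C=C(K,N,R,M)$ with the following property. Let $\psi\colon B\to\R$ be continuous and let $G$ be as in \eqref{eq:gap}. For $\m$-almost every $x\in B$, the function $G(x,\cdot)$ has a unique zero $T(x)$ in $B$. Every $\pi\in\mathcal P(B\times B)$ with first marginal $\mu$ satisfies
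\[
\int\dist(y,T(x))^2\,d\pi(x,y)\leq C\Big(\int G\,d\pi\Big)^{2\alpha}.
\]
\end{theorem}

If $\pi$ has marginals $\mu,\nu$ and $\psi$ is an optimal potential for them, then $\int G\,d\pi$ is the excess of the cost of $\pi$ over the optimal cost. The passage from an error bound to stability below is the one used in \cite{CPP}.

\begin{theorem}\label{th:stability}
Under Assumption \ref{ass}, there is $C=C(K,N,R,M)$ such that for all $\nu,\nu'\in\mathcal P(B)$,
\[
\|\dist(T_\nu,T_{\nu'})\|_{L^2(\mu)}\leq C\,W_1(\nu,\nu')^\alpha.
\]
Moreover, let $\mu'\in\mathcal P(B)$ be arbitrary, and let $\pi$ and $\pi'$ be optimal couplings for $(\mu,\nu)$ and $(\mu',\nu')$. Then
\[
W_2(\pi,\pi')\leq C\big(W_1(\mu,\mu')+W_1(\nu,\nu')\big)^\alpha.
\]
\end{theorem}

\begin{proof}
Set $w=W_1(\mu,\mu')+W_1(\nu,\nu')\leq2$. Let $(\varphi,\psi)$ and $(\varphi',\psi')$ be $1$-Lipschitz optimal pairs for the two problems, and let $G$ be the gap of the first. Then $T_\nu$ agrees $\mu$-almost everywhere with the map $T$ of Theorem \ref{th:error}. Optimality of $(\varphi,\psi)$ gives $\int(\varphi'-\varphi)\,d\mu+\int(\psi'-\psi)\,d\nu\leq0$. Therefore
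\begin{align*}
\int G\,d\pi'&=\int(\varphi'-\varphi)\,d\mu'+\int(\psi'-\psi)\,d\nu'\\
&\leq\int(\varphi'-\varphi)\,d(\mu'-\mu)+\int(\psi'-\psi)\,d(\nu'-\nu)\leq2w.
\end{align*}
By gluing, there is a random triple $(x,x',y')$ with $x\sim\mu$, $(x',y')\sim\pi'$ and $\mathbb E\,\dist(x,x')=W_1(\mu,\mu')$. Since $G$ is $2$-Lipschitz in its first variable, $\mathbb E\,G(x,y')\leq4w$. Theorem \ref{th:error} yields
\[
\mathbb E\,\dist(y',T_\nu(x))^2\leq Cw^{2\alpha}.
\]
When $\mu'=\mu$, we have $x'=x$ and $y'=T_{\nu'}(x)$, which proves the first claim. In general, $(x,T_\nu(x))$ has law $\pi$, so $W_2(\pi,\pi')^2\leq\mathbb E\,\dist(x,x')^2+Cw^{2\alpha}\leq Cw^{2\alpha}$.
\end{proof}

\subsection{An upper bound on the exponent}

\begin{theorem}\label{th:example}
For every integer $N\geq5$ there are $M,c>0$ such that the following holds for all small $\epsilon>0$. There exist a closed Riemannian $N$-manifold $X$ with $\Ric\geq-\sqrt N$ and diameter at most $3\pi$, and probability measures $\mu\leq M\,\mathrm{vol}/\mathrm{vol}(X)$, $\nu$ and $\nu'$, such that
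\[
W_1(\nu,\nu')\leq3\pi\epsilon,\qquad
\|\dist(T_\nu,T_{\nu'})\|_{L^2(\mu)}\geq c\,\epsilon^{2/(1+\sqrt{N-1})}.
\]
\end{theorem}

\begin{proof}
Here constants depend only on $N$. Set $n=N-2$ and $\beta=(\sqrt{N-1}-1)/2$, so that $\beta\geq1/2$ and $n=4\beta(\beta+1)$. On $X=S^{n+1}\times S^1$, use coordinates $(r,\xi,\theta)\in[0,\pi]\times S^n\times\R/2\pi\mathbb Z$ and the metric
\begin{equation}\label{eq:metric}
dr^2+f(r)^2g_{S^n}+h(r)^2d\theta^2,\qquad
f=\frac{\sqrt\epsilon\,\sin r}{(\epsilon^2+\sin^2r)^{1/4}},\qquad
h=(\epsilon^2+\sin^2r)^{-\beta/2}.
\end{equation}
Lemma \ref{lem:ricci} shows that this metric is smooth, that $\Ric\geq-\beta$, that the diameter is at most $3\pi$, and that the band $\{\pi/4\leq r\leq\pi/2\}$ carries a fraction at least $c$ of the volume. Let $\mu$ be the normalized volume of this band.

Denote by $y_\theta$ the points of the circle $\{r=0\}$. Let $\nu$ be the uniform measure on this circle and $\nu'=(1-\epsilon)\nu+\epsilon\delta_{y_0}$. Then $W_1(\nu,\nu')\leq3\pi\epsilon$. For $x=(r,\xi,\theta)$ in the band, we claim that
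\begin{equation}\label{eq:cost}
r^2+c|\theta-\theta'|^2\leq\dist(x,y_{\theta'})^2\leq r^2+C|\theta-\theta'|^2,
\end{equation}
where $|\cdot|$ is the distance in $\R/2\pi\mathbb Z$. The lower bound follows from $h^2\geq2^{-\beta}$. For the upper bound, move from radius $r$ to radius $r/2$ while turning from $\theta$ to $\theta'$ at constant rate, and then move radially. This path has length at most $(r^2/4+C|\theta-\theta'|^2)^{1/2}+r/2$.

By \eqref{eq:cost} and rotation invariance, $T_\nu(x)=y_\theta$. Write $T_{\nu'}(x)=y_{\theta'(x)}$ and $\Delta(x)=|\theta'(x)-\theta|$. The map $\theta\mapsto\max\{0,(\theta-2\pi\epsilon)/(1-\epsilon)\}$ on $[0,2\pi)$ sends $\nu$ to $\nu'$ and moves angles by at most $2\pi\epsilon$. Using it as a competitor in \eqref{eq:monge}, we get $\int\Delta^2\,d\mu\leq C\epsilon^2$ from \eqref{eq:cost}. On the other hand,
\[
\int\Delta\,d\mu\geq\int(\cos\theta'(x)-\cos\theta)\,d\mu=\epsilon.
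\]
The Paley--Zygmund inequality gives $\mu(\Delta\geq\epsilon/2)\geq c$.

A path of length $\ell$ starting on $\{r=0\}$ stays in $\{r\leq\ell\}$, where $h\geq(\epsilon^2+\ell^2)^{-\beta/2}$. Hence $\ell=\dist(T_\nu(x),T_{\nu'}(x))$ satisfies
\[
\Delta(x)\leq\ell(\epsilon^2+\ell^2)^{\beta/2}\leq(\epsilon^2+\ell^2)^{(1+\beta)/2}.
\]
For small $\epsilon$, it follows that $\ell\geq c\,\epsilon^{1/(1+\beta)}$ on $\{\Delta\geq\epsilon/2\}$. Since $1/(1+\beta)=2/(1+\sqrt{N-1})$, the proof is complete.
\end{proof}

\subsection{Comparison with earlier estimates on curved spaces}\label{sec:comparison}

On a fixed Riemannian manifold, \cite{KLM} proves \eqref{eq:question} with exponent $1/6$, for sources bounded above and below on a sufficiently regular domain. The estimate for maps in \cite{HZ} assumes an Alexandrov curvature bound. Both works first establish stability of potentials, which requires some connectedness of the source. Theorem \ref{th:stability} differs in three respects.
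\begin{enumerate}
\item It needs only a Ricci bound. In particular, its constant is uniform along collapsing sequences of manifolds with bounded diameter and Ricci curvature bounded below.
\item It makes no assumption on the shape of the support of $\mu$ and requires no lower bound on its density.
\item Under a sectional lower bound, it has the optimal exponent $1/4$ of the Euclidean case \cite{Merigot,Letrouit}.
\end{enumerate}
By Theorem \ref{th:example}, an estimate whose constant depends only on $K,N,R,M$ cannot have exponent $1/4$ when $N>50$, nor exponent $1/6$ when $N>122$. Unlike \cite{KLM,HZ}, we obtain no estimate for the potentials.

\section{An error bound for Kantorovich potentials}\label{sec:errorBound}

\subsection{Preliminary results}

We first state the shortening inequality, which is proved in Section \ref{sec:shortening}.

\begin{definition}
Let $\gamma^0,\gamma^1\colon[0,1]\to X$ be Lipschitz curves, with $\gamma^i$ going from $x_i$ to $y_i$. Their \emph{defect} is
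\[
g=\frac12\sum_{i=0}^1\int_0^1|\dot\gamma^i_u|^2\,du-\frac12\min\big\{\dist(x_0,y_0)^2+\dist(x_1,y_1)^2,\ \dist(x_0,y_1)^2+\dist(x_1,y_0)^2\big\}\geq0.
\]
\end{definition}

\begin{theorem}\label{th:shortening}
There is $C=C(\kappa,N)$ such that, in any $\RCD(-\kappa,N)$ space, any two $2$-Lipschitz curves with defect $g$ satisfy
\[
\min\{1,\dist(\gamma^0_t,\gamma^1_t)\}\leq C\,(\bar s\,\bar t\,)^{-90N}\big(\dist(\gamma^0_s,\gamma^1_s)+\sqrt g\,\big)\qquad\text{for all }s,t\in(0,1).
\]
\end{theorem}

Two geodesics of an optimal transport have zero defect. In that case the theorem is Mather's shortening lemma at interior times.

Now fix $\psi$, $\varphi$ and $G$ as in \eqref{eq:gap}. For $\eta\in(0,1/2]$, define
\begin{align*}
\Gamma_\eta&=\Big\{(z,y_0)\in B\times B:\ y_0\text{ minimizes }\tfrac{1-\eta}2\dist_z^2-\psi\text{ over }B\Big\},\\
\Reg_\eta&=\{\gamma_\eta:\ \gamma\colon[0,1]\to X\text{ is a geodesic with }(\gamma_0,\gamma_1)\in\Gamma_\eta\}.
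\end{align*}
Both sets are compact. The points of $\Reg_\eta$ are the minimizers of $\varphi+\frac{1-\eta}{2\eta}\dist_z^2$ as $z$ ranges over $B$, so $\Reg_\eta$ is the range of a proximal map. The next two lemmas play the roles of the covering estimate and of Carlier's inequality in \cite{CPP}.

\begin{lemma}\label{lem:singular}
We have $\m(B\setminus\Reg_\eta)\leq C\eta$.
\end{lemma}

\begin{proof}
Choose a Borel map $S\colon B\to B$ whose graph lies in $\Gamma_\eta$. Set $\mu_0=\m|_B$ and $\mu_1=S_\sharp\mu_0$. The set $\Gamma_\eta$ is the zero set of the gap associated with $\psi/(1-\eta)$. Hence $(\mathrm{id},S)_\sharp\mu_0$ is the optimal coupling of $\mu_0$ and $\mu_1$. The random geodesic of Proposition \ref{prop:density} therefore satisfies $\gamma_\eta\in\Reg_\eta$ almost surely, and
\[
\m(\Reg_\eta)\geq(1-\eta)^Ne^{-\eta\sqrt{\kappa N}}\geq1-C\eta.
\]
Both $B$ and $\Reg_\eta$ lie in the closed ball concentric with $B$ of radius $1/2+\eta$. By the Bishop--Gromov inequality \cite{Sturm}, this ball has measure at most $1+C\eta$. Subtracting gives the result.
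\end{proof}

\begin{lemma}\label{lem:defect}
Let $x=\gamma_\eta\in B$, where $\gamma$ is a geodesic from $z$ to $y_0$ and $(z,y_0)\in\Gamma_\eta$. For $y\in B$, set
\[
g(y)=\frac{\dist(z,x)^2}{2\eta}+\frac{\dist(x,y)^2}{2(1-\eta)}-\frac{\dist(z,y)^2}2.
\]
Then $G(x,y_0)=0$ and $0\leq g(y)\leq2G(x,y)$.
\end{lemma}

\begin{proof}
The triangle and Cauchy--Schwarz inequalities give $g(y)\geq0$. Let $\ell=\dist(z,y_0)$, so that $\dist(z,x)=\eta\ell$ and $\dist(x,y_0)=(1-\eta)\ell$. Minimality of $y_0$ means that
\[
\tfrac{1-\eta}2\dist(z,y)^2\geq\psi(y)+\tfrac{1-\eta}2\ell^2-\psi(y_0).
\]
Consequently,
\[
(1-\eta)g(y)\leq\Big(\frac12\dist(x,y)^2-\psi(y)\Big)-\Big(\frac{(1-\eta)^2\ell^2}2-\psi(y_0)\Big)=G(x,y)-G(x,y_0).
\]
Taking for $y$ a zero of $G(x,\cdot)$ shows that $G(x,y_0)=0$. The upper bound on $g(y)$ follows.
\end{proof}

\subsection{The error bound under a Ricci bound}

\begin{proof}[Proof of Theorem \ref{th:error}, general case]
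Let $x\in B\cap\Reg_\eta$, let $\gamma,z,y_0$ be as in Lemma \ref{lem:defect}, and let $y\in B$. Put $\gamma^0=\gamma$. Let $\gamma^1$ agree with $\gamma$ on $[0,\eta]$ and follow a geodesic from $x$ to $y$ on $[\eta,1]$. Both curves are $2$-Lipschitz. They start at the same point, so their defect is $g(y)$.

Apply Theorem \ref{th:shortening} with $s=\eta$ and $t=1-\epsilon$, where $0<\epsilon\leq1/2$. Each curve moves by at most $2\epsilon$ after time $t$, and $\dist(y,y_0)\leq1$. Therefore
\begin{equation}\label{eq:pointwise}
\dist(y,y_0)\leq C(\eta\epsilon)^{-90N}\sqrt{G(x,y)}+4\epsilon.
\end{equation}
Letting $\epsilon\to0$ shows that $y_0$ is the only zero of $G(x,\cdot)$. By Lemma \ref{lem:singular}, $T(x)$ is thus defined for $\m$-almost every $x\in B$. It is continuous on its domain because $\{G=0\}\subset B\times B$ is compact.

Set $\delta=\int G\,d\pi$. We use \eqref{eq:pointwise} with $\epsilon=\eta$ on $\Reg_\eta$, and the bound $\dist\leq1$ elsewhere:
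\[
\int\dist(y,T(x))^2\,d\pi\leq C\eta^{-360N}\delta+32\eta^2+\mu(B\setminus\Reg_\eta)\leq C\big(\eta^{-360N}\delta+\eta\big).
\]
Choose $\eta=\delta^{1/(360N+1)}$ if this number lies in $(0,1/2]$. If it exceeds $1/2$, the claim is trivial. If $\delta=0$, let $\eta\to0$.
\end{proof}

\subsection{The error bound under a sectional bound}

\begin{proof}[Proof of Theorem \ref{th:error}, Alexandrov case]
Keep the notation above and set $a=\dist(z,x)$, $b=\dist(x,y)$ and $b_0=\dist(x,y_0)$. Then $a=\eta b_0/(1-\eta)$. Let $\theta$ be the angle at $x$ between the geodesics toward $y_0$ and toward $y$; it may be chosen arbitrarily if $bb_0=0$. The adjacent angle, between the geodesics toward $z$ and toward $y$, is $\pi-\theta$. With $k=\sqrt\kappa$, Toponogov's hinge comparison \cite[Chapter 10]{BBI} gives
\begin{align*}
\cosh(k\,\dist(z,y))&\leq\cosh(k(a+b))-\sinh(ka)\sinh(kb)(1-\cos\theta),\\
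\cosh(k\,\dist(y,y_0))&\leq\cosh(k(b-b_0))+\sinh(kb)\sinh(kb_0)(1-\cos\theta).
\end{align*}
The function $u\mapsto\cosh(k\sqrt u)$ is increasing and bi-Lipschitz on $[0,4]$. Hence
\[
(a+b)^2-\dist(z,y)^2\geq c\,ab(1-\cos\theta),\qquad
\dist(y,y_0)^2\leq C\big((b-b_0)^2+bb_0(1-\cos\theta)\big).
\]
Expanding the squares in the definition of $g(y)$, we find
\[
2g(y)=\frac\eta{1-\eta}(b-b_0)^2+(a+b)^2-\dist(z,y)^2\geq c\,\eta\,\dist(y,y_0)^2.
\]
Thus $\dist(y,T(x))^2\leq CG(x,y)/\eta$ for $x\in B\cap\Reg_\eta$. Lemma \ref{lem:singular} now gives $\int\dist(y,T(x))^2\,d\pi\leq C(\delta/\eta+\eta)$. We conclude as before, with $\eta=\sqrt\delta$.
\end{proof}

\section{A shortening inequality under a Ricci bound}\label{sec:shortening}

\subsection{Preliminary results on the separation of heat kernels}

For $a,b\geq0$, with the convention $0\log0=0$, let
\[
H(a,b)=a\log\frac{2a}{a+b}+b\log\frac{2b}{a+b}.
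\]
Writing $\theta=(a-b)/(a+b)$, we have $H(a,b)=(a+b)\sum_{k\geq1}\theta^{2k}/(2k(2k-1))$. Hence
\begin{equation}\label{eq:H}
\frac{(a-b)^2}{2(a+b)}\leq H(a,b)\leq|a-b|\log2.
\end{equation}
Define
\[
J_\tau(x,x')=\int H\big(p_\tau(x,\cdot),p_\tau(x',\cdot)\big)\,d\m,
\]
which is twice the Jensen--Shannon divergence of the two kernels. It detects whether $\dist(x,x')$ is smaller or larger than $\sqrt\tau$.

\begin{lemma}\label{lem:scale}
Let $0<\tau\leq\tau_0$ and $r=\dist(x,x')$. If $\tau\geq256r^2$, then $J_\tau(x,x')\leq1/16$. If $\tau\leq r^2/(128N)$, then $J_\tau(x,x')\geq9/16$.
\end{lemma}

\begin{proof}
Let $V=\|p_\tau(x,\cdot)-p_\tau(x',\cdot)\|_{L^1(\m)}$. By \eqref{eq:H} and Cauchy--Schwarz, $V^2/4\leq J_\tau(x,x')\leq V$. Proposition \ref{prop:heat}(b) and $e^{2\kappa\tau}\leq2$ give
\begin{equation}\label{eq:TV}
V=\sup_{\|f\|_\infty\leq1}\big(P_\tau f(x)-P_\tau f(x')\big)\leq r/\sqrt\tau.
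\end{equation}
This proves the first claim.

For the second, use Lemma \ref{lem:moment} with $z=x$ and Markov's inequality. The kernel $p_\tau(x,\cdot)$ gives mass at most $16N\tau/r^2\leq1/8$ to the complement of the open ball of radius $r/2$ around $x$. The same holds for $x'$. The two balls are disjoint, so $V\geq3/2$.
\end{proof}

The next lemma is the core of the argument. Set
\[
C_1=8\sqrt{\kappa N}+16\kappa,\qquad h_0=\frac N{N+C_1}.
\]

\begin{lemma}\label{lem:key}
Let $\gamma^0,\gamma^1$ be $2$-Lipschitz curves with defect $g<\tau_0$. Let $0<s<t<1$ satisfy $t-s\leq\min\{s,1-t,h_0\}$. Then
\[
\int_g^{\tau_0}\big(J_\tau(\gamma^0_t,\gamma^1_t)-J_\tau(\gamma^0_s,\gamma^1_s)\big)^2\,\frac{d\tau}\tau\leq28N.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: a common potential.} Let $x_i,y_i$ be the endpoints of $\gamma^i$, and write $\mathcal A_{[u,v]}=\frac12\sum_i\int_u^v|\dot\gamma^i|^2$. Duality for the $2\times2$ assignment problem provides numbers $a_i,b_j$ with
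\[
b_j-a_i\leq\tfrac12\dist(x_i,y_j)^2\quad\text{for all }i,j,\qquad
\sum_i(b_i-a_i)=\mathcal A_{[0,1]}-g.
\]
Adding a common constant to all four numbers, we may assume $b_0,b_1\leq0$. For $u\in(0,1)$, define
\[
\Phi_u=\min\Big\{0,\ a_0+\frac{\dist_{x_0}^2}{2u},\ a_1+\frac{\dist_{x_1}^2}{2u}\Big\}.
\]
For $u\in[s,t]$, these functions vanish outside a fixed bounded set and are jointly Lipschitz in time and space. In particular,
\[
Z=\int_s^t\!\int|\nabla\Phi_u|^2\,d\m\,du<\infty.
\]
At a given point, let $D$ be the largest of the distances $\dist_{x_i}$ among the indices $i$ attaining the minimum, with $D=0$ if there is none. The right derivative of $\Phi_u$ in $u$ equals $-D^2/(2u^2)$, and $\lip\Phi_u\leq D/u$. Therefore
\begin{equation}\label{eq:HJ}
\partial_u^+\Phi_u\leq-\tfrac12|\nabla\Phi_u|^2\qquad\m\text{-almost everywhere}.
\end{equation}

Since $\dist(x_i,y_j)^2\leq\dist_{x_i}^2/u+\dist_{y_j}^2/(1-u)$ and $b_j\leq0$, we have, for $i=0,1$,
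\[
b_i-\frac{\dist_{y_i}^2}{2(1-u)}\leq\Phi_u\leq a_i+\frac{\dist_{x_i}^2}{2u}.
\]
Let $0<\tau\leq\tau_0$. Apply $P_\tau$ to these inequalities and use Lemma \ref{lem:moment}, together with $\dist(x_i,\gamma^i_s)\leq2s$ and $\dist(y_i,\gamma^i_t)\leq2(1-t)$. This gives
\begin{align*}
P_\tau\Phi_s(\gamma^i_s)&\leq a_i+\frac12\int_0^s|\dot\gamma^i|^2+\tau\Big(\frac{2N}s+2\sqrt{\kappa N}\Big),\\
P_\tau\Phi_t(\gamma^i_t)&\geq b_i-\frac12\int_t^1|\dot\gamma^i|^2-\tau\Big(\frac{2N}{1-t}+2\sqrt{\kappa N}\Big).
\end{align*}
Subtracting and summing over $i$, we obtain
\begin{equation}\label{eq:lower}
\sum_i\big(P_\tau\Phi_t(\gamma^i_t)-P_\tau\Phi_s(\gamma^i_s)\big)\geq\mathcal A_{[s,t]}-g-\tau\Big(\frac{4N}s+\frac{4N}{1-t}+8\sqrt{\kappa N}\Big).
\end{equation}

\textbf{Step 2: dissipation in $\tau$.} Fix a regularization parameter $\varepsilon>0$. Define the following functions on $X$, which depend on $u$ and $\tau$:
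\[
\rho^i=p_\tau(\gamma^i_u,\cdot),\qquad q^i=\rho^i+\varepsilon,\qquad
L^i=\partial_iH(q^0,q^1)=\log\frac{2q^i}{q^0+q^1}.
\]
The function $H(\varepsilon+\cdot,\varepsilon+\cdot)$ has bounded second derivatives on $[0,\infty)^2$, and its gradient vanishes at the origin. By Proposition \ref{prop:heat}(a), each $L^i$ is therefore bounded, Lipschitz and in $W^{1,2}$. The chain rule gives the cancellation
\begin{equation}\label{eq:cancel}
q^0\nabla L^0+q^1\nabla L^1=0.
\end{equation}
Set
\[
I(u,\tau)=\int H(q^0,q^1)\,d\m,\qquad F(u,\tau)=\sum_i\int q^i|\nabla L^i|^2\,d\m.
\]
By \eqref{eq:H}, $0\leq I\leq2\log2$. We have $\nabla\rho^i=q^i\big(\nabla L^i+\nabla\log(q^0+q^1)\big)$. The heat equation and \eqref{eq:cancel} then give
\[
\partial_\tau I=-\sum_i\int\langle\nabla L^i,\nabla\rho^i\rangle\,d\m=-F.
\]
In particular, $F$ is jointly measurable and
\begin{equation}\label{eq:budget}
\int_0^{\tau_0}F(u,\tau)\,d\tau\leq2\log2\qquad\text{for every }u.
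\end{equation}

\textbf{Step 3: variation in $u$.} Fix $\tau\in(0,\tau_0]$ and $\lambda\in\R$. We now display the dependence on $u$ by a subscript. Consider
\[
\Theta(u)=\sum_iP_\tau\Phi_u(\gamma^i_u)+\lambda I(u,\tau),\qquad u\in[s,t].
\]
The curve $u\mapsto\rho^i_u$ is Lipschitz in $L^\infty$ by Proposition \ref{prop:heat}(a), and in $L^1$ by \eqref{eq:TV}. It is thus Lipschitz in $L^2$ as well, and $\Theta$ is Lipschitz.

Fix $u$ at which $\Theta$ is differentiable and both metric speeds exist. Put $f^i=\Phi_u+\lambda L^i_u$. Taylor's formula for $H$ gives, as $h\downarrow0$,
\[
\Theta(u+h)-\Theta(u)=\sum_i\big(P_\tau f^i(\gamma^i_{u+h})-P_\tau f^i(\gamma^i_u)\big)+\sum_i\int(\Phi_{u+h}-\Phi_u)\rho^i_u\,d\m+O(h^2).
\]
Divide by $h$. By Proposition \ref{prop:heat}(b), the $i$-th term of the first sum has upper limit at most
\[
|\dot\gamma^i_u|\,\lip(P_\tau f^i)(\gamma^i_u)\leq\frac{e^{2\kappa\tau}}2|\dot\gamma^i_u|^2+\frac12\int|\nabla f^i|^2\rho^i_u\,d\m.
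\]
For the second sum, use \eqref{eq:HJ} and dominated convergence. We get
\[
\Theta'(u)\leq\frac{e^{2\kappa\tau}}2\sum_i|\dot\gamma^i_u|^2+\frac12\sum_i\int\big(|\nabla f^i|^2-|\nabla\Phi_u|^2\big)\rho^i_u\,d\m.
\]
Expand the square, and use $\sum_i\rho^i\nabla L^i=-\varepsilon\sum_i\nabla L^i$, which is \eqref{eq:cancel}. Almost everywhere,
\begin{align*}
\sum_i\big(|\nabla f^i|^2-|\nabla\Phi_u|^2\big)\rho^i
&=\lambda^2\sum_i\rho^i|\nabla L^i|^2-2\lambda\varepsilon\sum_i\langle\nabla\Phi_u,\nabla L^i\rangle\\
&\leq\lambda^2\sum_iq^i|\nabla L^i|^2+2\varepsilon|\nabla\Phi_u|^2.
\end{align*}
Integrating over $[s,t]$, we obtain
\begin{equation}\label{eq:upper}
\Theta(t)-\Theta(s)\leq e^{2\kappa\tau}\mathcal A_{[s,t]}+\varepsilon Z+\frac{\lambda^2}2\int_s^tF(u,\tau)\,du.
\end{equation}

\textbf{Step 4: summation over scales.} We have $\mathcal A_{[s,t]}\leq4$ and $e^{2\kappa\tau}-1\leq4\kappa\tau$. Combining \eqref{eq:lower} and \eqref{eq:upper} gives
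\[
\lambda\big(I(t,\tau)-I(s,\tau)\big)\leq g+\varepsilon Z+\tau\Big(\frac{4N}s+\frac{4N}{1-t}+C_1\Big)+\frac{\lambda^2}2\int_s^tF(u,\tau)\,du.
\]
By the assumption on $t-s$, the last bracket is at most $9N/(t-s)$. If $\tau\geq g+\varepsilon Z$, the terms not involving $\lambda$ therefore sum to at most $10N\tau/(t-s)$. Optimizing over $\lambda\in\R$, we find
\[
\big(I(t,\tau)-I(s,\tau)\big)^2\leq\frac{20N\tau}{t-s}\int_s^tF(u,\tau)\,du.
\]
Integrate against $d\tau/\tau$ and use \eqref{eq:budget}. For small $\varepsilon$,
\[
\int_{g+\varepsilon Z}^{\tau_0}\big(I(t,\tau)-I(s,\tau)\big)^2\,\frac{d\tau}\tau\leq40N\log2\leq28N.
\]
As $\varepsilon\to0$, we have $I(u,\tau)\to J_\tau(\gamma^0_u,\gamma^1_u)$ by \eqref{eq:H} and dominated convergence. Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of the shortening inequality}

\begin{proof}[Proof of Theorem \ref{th:shortening}]
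If $g\geq\tau_0$, the claim is trivial, so assume $g<\tau_0$. Set
\[
r(u)=\dist(\gamma^0_u,\gamma^1_u),\qquad\omega(u)=\min\big\{\tau_0,\max\{r(u)^2,g\}\big\}.
\]
Let $u,v$ be the endpoints, in either order, of an interval allowed in Lemma \ref{lem:key}. We claim that
\begin{equation}\label{eq:step}
\omega(v)\leq e^{124N}\omega(u).
\end{equation}
We may assume $\omega(u)<\tau_0$, so that $\omega(u)=\max\{r(u)^2,g\}$. Put
\[
\tau_1=256\,\omega(u),\qquad\tau_2=\frac{\min\{r(v)^2,\tau_0\}}{128N}.
\]
If $\tau_1<\tau<\tau_2$, then $g<\tau<\tau_0$, and Lemma \ref{lem:scale} gives
\[
J_\tau(\gamma^0_v,\gamma^1_v)-J_\tau(\gamma^0_u,\gamma^1_u)\geq\tfrac12.
\]
Lemma \ref{lem:key} then forces $\tau_2\leq e^{112N}\tau_1$, also in the case $\tau_1=0$. Thus
\[
\min\{r(v)^2,\tau_0\}\leq2^{15}Ne^{112N}\omega(u)\leq e^{124N}\omega(u).
\]
Together with $g\leq\omega(u)$, this proves \eqref{eq:step}.

For $s\leq1/2$, define $s_0=s$ and $s_{j+1}=\min\{2s_j,\,s_j+h_0,\,1/2\}$. Each step is allowed in Lemma \ref{lem:key}, and the sequence reaches $1/2$ after at most $\log_2(1/s)+1/h_0$ steps. A symmetric construction applies to $s\geq1/2$. We go from $s$ to $1/2$ and then from $1/2$ to $t$, applying \eqref{eq:step} at each step. Since $124/\log2<180$,
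\[
\omega(t)\leq C(\bar s\,\bar t\,)^{-180N}\omega(s).
\]
Finally, $\omega(t)\geq\tau_0\min\{1,r(t)^2\}$ and $\omega(s)\leq r(s)^2+g$. Taking square roots concludes the proof.
\end{proof}

\begin{remark}
For two geodesics that agree on an initial interval, the defect vanishes. Theorem \ref{th:shortening} then recovers Deng's non-branching theorem \cite{Deng}.
\end{remark}

\section{Conclusion}

A lower Ricci bound and an upper dimension bound suffice for H\"older stability of optimal maps and couplings, for any source with bounded density and bounded support. This answers the question of Kitagawa, Letrouit and M\'erigot for maps on $\RCD(K,N)$ spaces. It also reveals a difference between the two notions of curvature: the exponent is $1/4$ under a sectional bound, but must tend to zero with $1/N$ under a Ricci bound.

We have not determined the optimal exponent in the Ricci case. For integers $N\geq5$, it lies between $1/(720N+2)$ and $2/(1+\sqrt{N-1})$. We made no attempt to optimize the number $720$, and we do not know whether the correct order is $1/N$, $1/\sqrt N$, or in between.

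\appendix

\section{Proof of the moment estimate}\label{app:moment}

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Let $\chi\colon[0,\infty)\to[0,\infty)$ be smooth, concave and eventually constant, with $\chi(0)=0$ and $\chi'(0)=1$. Write $p=p_\tau(x,\cdot)$. Apply Proposition \ref{prop:heat}(a) to $\chi(\dist_z^2)-\chi(\infty)$, and then Proposition \ref{prop:heat}(c) to $h=\chi'(\dist_z^2)p$. Since $\chi''\leq0$,
\begin{align}
\partial_\tau P_\tau\big(\chi(\dist_z^2)\big)(x)
&=-\int\big\langle\nabla\dist_z^2,\nabla(\chi'(\dist_z^2)p)\big\rangle\,d\m+\int\chi''(\dist_z^2)|\nabla\dist_z^2|^2p\,d\m\nonumber\\
&\leq2N+2\sqrt{\kappa N}\,P_\tau\big(\dist_z\,\chi'(\dist_z^2)\big)(x).\label{eq:chi}
\end{align}

First take $z=x$ and set $m(\tau)=P_\tau(\chi(\dist_x^2))(x)$. Concavity gives $w\chi'(w)^2\leq\chi(w)$, so
\[
m'\leq2N+2\sqrt{\kappa Nm}\leq3N+\kappa m.
\]
As $m(0+)=0$ and $\kappa\tau\leq1/5$, Gronwall's lemma yields $m(\tau)\leq3N\tau e^{\kappa\tau}\leq4N\tau$. Replace $\chi$ by $n\chi(\cdot/n)$, which increases to the identity as $n\to\infty$. We get $P_\tau(\dist_x^2)(x)\leq4N\tau$.

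For general $z$, it follows that $P_\tau\dist_z(x)\leq\dist(x,z)+2\sqrt{N\tau}$. The right side of \eqref{eq:chi} is then at most
\[
2N+2\sqrt{\kappa N}\,\dist(x,z)+4N\sqrt{\kappa\tau}\leq4N+2\sqrt{\kappa N}\,\dist(x,z).
\]
Integrate in $\tau$ and remove the truncation in the same way.
\end{proof}

\section{Curvature of the examples}

\begin{lemma}\label{lem:ricci}
Let $0<\epsilon\leq1$, let $n\geq3$ be an integer, and let $\beta>0$ satisfy $n=4\beta(\beta+1)$. The metric \eqref{eq:metric} is smooth on $S^{n+1}\times S^1$. It has $\Ric\geq-\beta$ and diameter at most $3\pi$. The band $\{\pi/4\leq r\leq\pi/2\}$ carries a fraction at least $c(n)>0$ of the volume.
\end{lemma}

\begin{proof}
Around $r=0$ and $r=\pi$, the function $f$ is odd and $h$ is even. Also $f'(0)=1$ and $f'(\pi)=-1$. Hence the metric is smooth. Set
\[
u=\epsilon^2+\sin^2r,\qquad a=\frac{\sin r\cos r}u,\qquad b=\frac{\cos^2r}u,\qquad\sigma=\frac{\sin^2r}u.
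\]
Then $\sigma\leq1$, $a^2\leq b$ and $a'=b-\sigma-2a^2$. From $f'/f=\cot r-a/2$ and $h'/h=-\beta a$, we compute
\begin{align*}
\frac{f''}f&=-1-\frac32b+\frac\sigma2+\frac54a^2\leq-\frac12-\frac b4,\\
\frac{h''}h&=-\beta(b-\sigma)+\beta(\beta+2)a^2\leq\beta+\frac n4b,\\
\frac{f'h'}{fh}&=-\beta\Big(b-\frac{a^2}2\Big)\leq-\frac\beta2b.
\end{align*}
In particular, $f$ is concave, so $|f'|\leq1$. Note that $\beta\geq1/2$. The eigenvalues of the Ricci tensor of this doubly warped product, in the directions $r$, $\xi$ and $\theta$, are
\begin{align*}
-n\frac{f''}f-\frac{h''}h&\geq\frac n2-\beta\geq0,\\
-\frac{f''}f+(n-1)\frac{1-f'^2}{f^2}-\frac{f'h'}{fh}&\geq0,\\
-\frac{h''}h-n\frac{f'h'}{fh}&\geq-\beta+nb\Big(\frac\beta2-\frac14\Big)\geq-\beta.
\end{align*}

Every point is within distance $\pi/2$ of the slice $\{r=\pi/2\}$, on which $f,h\leq1$. This gives the diameter bound. Finally, the volume density in $r$ is proportional to $(\sin r)^nu^{-n/4-\beta/2}$. This function is at most $(\sin r)^{n/2-\beta}\leq1$ everywhere, and it is at least $c(n)$ on the band.
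\end{proof}

\end{document}
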